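# Reduction by stages for affine W-algebras at every level

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine when two successive Drinfeld–Sokolov reductions, along commuting $\mathfrak{sl}_2$-triples, give the W-algebra of the diagonal triple. The criterion holds in all types and at all levels. It proves a conjecture of Creutzig–Fasquel–Linshaw–Nakatsuka and a conjecture of Genra–Juillard. We show that reductions taken in the wrong order need not agree even up to free fields. We also establish partial and inverse Hamiltonian reduction in type A for all comparable orbits at all levels.

## 1. Introduction

Let $\mathfrak g$ be a complex simple Lie algebra or a basic classical simple Lie superalgebra, and let $k\in\mathbb C$ be arbitrary. Write $V=V^k(\mathfrak g)$ and $W^k(\mathfrak g,f)=H_f(V)$, where $H_f$ is Drinfeld–Sokolov reduction.

Let $\mathfrak s_i=\langle e_i,h_i,f_i\rangle$, $i=1,2$, be commuting $\mathfrak{sl}_2$-triples in $\mathfrak g_{\bar0}$, and put $f=f_1+f_2$. The algebra $W^k(\mathfrak g,f_1)$ contains currents for the centralizer $\mathfrak a$ of $\mathfrak s_1$, so it can be reduced again along $f_2$. The problem is to compare $H_{f_2}H_{f_1}$ with $H_f$.

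### Previous results

- Creutzig, Fasquel, Linshaw and Nakatsuka [CFLN, Conjecture A] conjectured that every reduction in $\mathfrak{sl}_N$ is a composite of hook-type reductions, both on $V$ and on the Kazhdan–Lusztig category. They proved equality of characters, and the algebra statement for $N\le5$. See also [FFFN].
- Genra and Juillard [GJ], extending [MR], proved reduction by stages for the algebras at all levels, under compatibility conditions on two good gradings. Their type A examples lengthen one row using rows of length one. The general splitting of a partition into top and bottom rows is their Conjecture 4.
- Creutzig, Kovalchuk and Linshaw [CKL, Conjecture 3.1] proposed a version beyond type A. They expected the opposite order of reductions to change the result only by free fields; compare [CDM, Conjecture 4.5].
- Morgan [Mo] proposed partial reductions between all comparable orbits in type A. For affine W-algebras these are known at *generic* level [FN, BN]. Inverse reduction is known at generic level in $\hbar$-adic form [BN], and at arbitrary level in special families [Se, Ad, Fe, FKN].

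### New results

An irreducible $\mathfrak s_1\times\mathfrak s_2$-constituent of $\mathfrak g$ has *type* $(r_1,r_2)$ if these are its highest weights. For a symplectic superspace $P$, let $\mathcal S(P)$ be the associated algebra of $\beta\gamma$-systems and free fermions.

**Theorem A.** Consider the condition

$$r_2\le r_1+1\quad\text{for every constituent with } r_1>0. \tag{$*$}$$

1. If $(*)$ holds, there is an isomorphism of graded vertex algebras
$$H_{f_2}\big(W^k(\mathfrak g,f_1)\big)\cong W^k(\mathfrak g,f)\otimes\mathcal S(P).$$
Here $P$ has conformal weight $\frac12$, and has one basis vector, of the same parity, for each constituent of type $(r,r+1)$ with $r>0$.
2. If $(*)$ holds and $\mathfrak g$ is a Lie algebra, then $H_{f_2}H_{f_1}(M)\cong H_f(M)\otimes\mathcal S(P)$ naturally on the Kazhdan–Lusztig category, compatibly with algebra and module structures.
3. If $(*)$ fails, $H_{f_2}(W^k(\mathfrak g,f_1))$ has a vector of weight $\le0$ outside $\mathbb C\mathbf 1$.

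Hence the iterated reduction is isomorphic to $W^k(\mathfrak g,f)$ as a graded vertex algebra if and only if $r_2\le r_1$ whenever $r_1>0$.

In classical types, call the triples *disjoint* if no constituent of the defining representation is nontrivial for both.

**Corollary B.** For disjoint triples, Theorem A holds with $P=0$ if every nontrivial Jordan block of $f_1$ is at least as long as every block of $f_2$. Both parts of [CFLN, Conjecture A], and [GJ, Conjecture 4], hold at every level.

**Theorem C.** For disjoint triples in $\mathfrak{sl}_N$, suppose $(*)$ fails. That is, $f_1$ has a block of size $m\ge2$ and $f_2$ has a block of size $n\ge m+2$. Then for every $k$ and all finite-dimensional symplectic superspaces $E,E'$,
$$H_{f_2}\big(W^k(\mathfrak{sl}_N,f_1)\big)\otimes\mathcal S(E)\not\cong W^k(\mathfrak{sl}_N,f)\otimes\mathcal S(E'),$$
even as ungraded vertex algebras.

Let $\Pi$ be the half-lattice vertex algebra, that is, chiral differential operators on $\mathbb G_m$.

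**Theorem D.** Let $\mathfrak g=\mathfrak{sl}_N$. Let the partition $\nu$ arise from the partition $\mu$ by moving one box from row $j$ to row $i<j$, and put $n=j-i$. At every level, $W^k(\mathfrak g,\mu)$ has commuting currents $\mathsf e_1,\dots,\mathsf e_n$ with the following properties.

1. The reduction $H_{\mathfrak n}$ with BRST element $\sum_a c^a(\mathsf e_a+\delta_{a1})$ satisfies $H_{\mathfrak n}H_\mu\cong H_\nu$ on the Kazhdan–Lusztig category, compatibly with algebra and module structures.
2. For every quotient $M$ of $V$ there is a vertex algebra homomorphism
$$H_\mu(M)\to H_\nu(M)\otimes\Pi\otimes\beta\gamma^{\otimes(n-1)}$$
that identifies its target with the localization at $\mathsf e_{1(-1)}$. It is injective for $M=V$.

Comparable partitions are joined by a chain of such moves. So Theorem D gives partial and inverse reductions for every comparable pair.

### Method

We use the main idea of Canepa and Schiavina [CS]. Inside a BFV complex, suitable generators together with their differentials generate a coisotropic differential ideal. Reducing the complex by this ideal gives the complex of the remaining constraints. Lemma 1 is a vertex algebra version of this principle; a related intermediate complex appears in [AKM].

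We apply the lemma along a path of gradings, a device taken from [BG] and from the theory of Whittaker models [GGS]. The localization in Theorem D follows the viewpoint of [Se, Ad, BN].

## 2. Conventions and quoted results

Formulas are written for even elements, with Koszul signs understood. Dimensions count even and odd parts separately. Symbols such as $\mathfrak g(h\ge1)$ denote sums of eigenspaces of $\operatorname{ad}h$. Cohomology without a superscript is in degree zero.

The category $\mathrm{KL}(\mathfrak g)$ consists of the $\hat{\mathfrak g}$-modules of the given level that are graded by real conformal weights and are locally finite over $\mathfrak g[z]$. Each is a union of finitely generated graded submodules. These have finite-dimensional weight spaces, with weights bounded below.

A natural isomorphism is *multiplicative* if it respects products whenever $M$ is a vertex algebra receiving a map from $V$, and respects modules over such algebras.

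For a superspace $E$ with an even skew-supersymmetric form, possibly degenerate, $\mathcal S(E)$ is freely generated by fields $\Phi_v$ with $[\Phi_{v\,\lambda}\Phi_w]=\langle v,w\rangle$. The ghost system $\mathcal F(\mathfrak u)$ is of this form. It has generators $b_u$ for $u\in\mathfrak u$, and $c^\alpha$ dual to a basis $u_\alpha$.

A *grading element* is an even $s\in\mathfrak g$ that is diagonalizable with real eigenvalues on all finite-dimensional modules. A *datum* $D=(\mathfrak u,E,\rho)$ consists of:

- a subalgebra $\mathfrak u\subset\mathfrak g(s>0)$ stable under a grading element $s$;
- a symplectic superspace $E$;
- an even map $\rho=\rho_0+\rho_1+\rho_2:\mathfrak u\to\mathbb C\oplus E\oplus S^2E\subset\mathcal S(E)$ with $[\rho(u)_\lambda\rho(v)]=\rho([u,v])$.

Its BRST complex is $C_D(M)=M\otimes\mathcal S(E)\otimes\mathcal F(\mathfrak u)$, with $d=Q_{(0)}$ and
$$Q=\sum c^\alpha\big(u_\alpha+\rho(u_\alpha)\big)-\tfrac12\sum c^\alpha c^\beta b_{[u_\alpha,u_\beta]}.$$
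The level and the Killing form of $\mathfrak u$ vanish on $\mathfrak u$ by positivity of the grading, so $d^2=0$.

Put $\chi=(f|\cdot)$ and $\omega(u,v)=\chi([u,v])$, and define $\chi_i,\omega_i$ likewise from $f_i$. Suppose the radical $\mathfrak v$ of $\omega|_{\mathfrak u}$ contains $[\mathfrak u,\mathfrak u]$. Then
$$D(\mathfrak u)=\big(\mathfrak u,\ \mathfrak u/\mathfrak v,\ u\mapsto\chi(u)+\Phi_{\bar u}\big)$$
is a datum. We write $H^\bullet_{\mathfrak u}$ for its cohomology.

Let $h$ define a good grading for $f$: its eigenvalues are integers, $[h,f]=-2f$, and $\mathfrak g^f\subset\mathfrak g(h\le0)$. Then $D(\mathfrak g(h\ge1))$ gives the usual complex $C_f$. If $u$ has $h$-degree $j$, the fields $u,b_u,\Phi_{\bar u}$ have conformal weight $1-j/2$, and the dual ghost has weight $j/2$. We use Dynkin gradings unless stated otherwise.

We quote three results.

**(F1)** [KRW, KW]. For $x\in\mathfrak g^f(h=0)$ put $J^x=x+x^{\rm gh}+x^{\rm ne}$. The last two terms are the quadratic fields that induce the action of $x$ on the ghosts and on the $\Phi$'s. The $J^x$ are closed and form an affine algebra at an invariant level. The cohomology of $C_f(V)$ lies in degree zero and is represented by a subalgebra of cocycles. This subalgebra is freely generated by fields corresponding to a basis of $\mathfrak g^f$, with weights $1-h/2$. The weight-one generators are the $J^x$.

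**(F2)** [Ar, §4]. For a simple Lie algebra, any level and $M\in\mathrm{KL}$, we have $H^i_f(M)=0$ for $i\ne0$.

**(F3)** [Ar, §4; GG]. In the same setting let $S_f=f+\mathfrak g^e$ and $\bar M=M/z^{-2}\mathfrak g[z^{-1}]M$. Classical BRST reduction is restriction to $S_f$, and the natural map
$$H_f(M)\to\bar M\otimes_{\mathbb C[\mathfrak g^*]}\mathbb C[S_f]$$
is onto. Zhu's $C_2$ Poisson algebra of $W^k(\mathfrak g,f)$ is $\mathbb C[S_f]$. With our signs, $\mathfrak g^*$ is identified with $\mathfrak g$ by $-(\cdot|\cdot)$.

Both (F2) and (F3) pass from finitely generated modules to all of KL by direct limits.

## 3. Reduction inside a BRST complex

**Lemma 1.** Let $D=(\mathfrak u,E,\rho)$ be a datum and let $L\subset E$ be isotropic. Put $E'=L^\perp/L$ and $\mathfrak u'=\rho_1^{-1}(L^\perp)$. Assume:

1. $\rho_2(\mathfrak u)\subset S^2(L^\perp)$ and $\rho_1(\mathfrak u)+L^\perp=E$.
2. $\mathfrak u'$ is $s$-stable, and $E'$ has a real grading, with form of degree zero, for which $\mathfrak u\to S^2(L^\perp)\to S^2E'$ preserves degrees.

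Then $\rho':\mathfrak u'\to\mathcal S(L^\perp)\to\mathcal S(E')$ defines a datum $D'$, and $H_D^\bullet\cong H_{D'}^\bullet$ multiplicatively on KL.

*Proof.* For $l\in L$, the bracket $[\rho(u)_\lambda\Phi_l]=\langle\rho_1(u),l\rangle$ is a scalar. The Jacobi identity therefore gives $[\mathfrak u,\mathfrak u]\subset\mathfrak u'$, so $D'$ is a datum.

Choose an $s$-stable complement $Y$ of $\mathfrak u'$, with basis $y_i$ and dual ghosts $c^i$. By (1), $d$ maps $\Phi_L$ isomorphically onto the span of the $c^i$. Put
$$\Gamma=\Phi_L\oplus d\Phi_L.$$
This is an isotropic subspace of the space of free fields and ghosts. Consider the natural multiplicative maps
$$C_D(M)\ \hookleftarrow\ Z=M\otimes\mathcal S(\Gamma^\perp)\ \twoheadrightarrow\ M\otimes\mathcal S(\Gamma^\perp/\Gamma)=C_{D'}(M).$$
We show that both are quasi-isomorphisms. We may assume that $M$ is finitely generated.

Choose a splitting $E=L\oplus E'\oplus L^\vee$, with $L^\vee$ isotropic and $E'$ orthogonal to $L\oplus L^\vee$. Let $\beta_i$ be the $L^\vee$-component of $\rho_1(y_i)$, and put $\Gamma^\vee=\Phi_{L^\vee}\oplus b_Y$. As a vector space,
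$$C_D(M)=C_{D'}(M)\otimes\mathcal S(\Gamma)\otimes\mathcal S(\Gamma^\vee).$$
Let $p$ and $q$ be the polynomial degrees in the last two factors.

No $b_{y_i}$ occurs in $Q$. Hence
$$Q=Q'+K+R,\qquad K=\sum c^i\beta_i,$$
where $Q'$ is the BRST element of $D'$, and each term of $R$ has a factor in $\Gamma$ and no factor in $\Gamma^\vee$.

The operator $K_{(0)}$ is the Koszul differential $\Phi_l\mapsto d\Phi_l$, $b_{y_i}\mapsto\beta_i$. It preserves $p$ and $q$. It is acyclic on each of $\mathcal S(\Gamma)$ and $\mathcal S(\Gamma^\vee)$ in positive polynomial degree.

Every mode of a field in $\Gamma$ either raises $p$ or lowers $q$. So $Z=\{q=0\}$ is a subcomplex on which $R_{(0)}$ strictly raises $p$. In particular, $Z\to C_{D'}(M)$ is a chain map.

*The inclusion.* Filter $C_D(M)$ increasingly by $q$. The graded pieces are tensor products of the complex $Z$ with the degree-$q$ part of $\mathcal S(\Gamma^\vee)$. They are acyclic for $q>0$. The filtration is exhaustive and bounded below, so $C_D(M)/Z$ is acyclic.

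*The projection.* Its kernel is $I=\{p>0\}\subset Z$. The decreasing filtration by $p$ has acyclic graded pieces, but it is not finite. We reduce to a situation where it is.

Define a weight $w$ on $Z$ using the given grading of $M$ and the conformal weights
$$w(b)=1,\qquad w(c)=w(\Phi_L)=0,\qquad w(\Phi_{E'})=\tfrac12.$$
Define a second grading $\sigma$ using $s$ on $M$ and on the ghosts, and using (2) on $E'$. Grade $\Phi_L$ so that $\Phi_l\mapsto d\Phi_l$ preserves $\sigma$.

All terms of $Q'+R$ have $w\le1$, and those with $w=1$ have $\sigma=0$. Also $K_{(0)}$ preserves both gradings. So $d$ does not raise $w$, and its $w$-preserving part preserves $\sigma$.

Every generator with $w=0$ has $\sigma<0$, so the $(w,\sigma)$-homogeneous pieces are finite-dimensional. Thus $\operatorname{gr}_wI$ is a direct sum of finite-dimensional complexes. On each of them the $p$-filtration is finite, with acyclic graded pieces by the Künneth formula. Hence $\operatorname{gr}_wI$ is acyclic. The $w$-filtration is exhaustive and bounded below, so $I$ is acyclic. ∎

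**Lemma 2 (exchange).** Suppose $D(\mathfrak u)$ is defined, with radical $\mathfrak v$. Let $\mathfrak u'$ be an $s$-stable subspace with $\mathfrak v\subset\mathfrak u'\subset\mathfrak u$, and let $\mathfrak v'$ be the radical of $\omega|_{\mathfrak u'}$. Then, multiplicatively,
$$H^\bullet_{\mathfrak u'}(M)\cong H^\bullet_{\mathfrak u}(M)\otimes\mathcal S(P),$$
where $P$ is symplectic and
$$\dim P=(\dim\mathfrak u+\dim\mathfrak v)-(\dim\mathfrak u'+\dim\mathfrak v').$$
In particular, $P=0$ if $\mathfrak u'/\mathfrak v$ is coisotropic in $\mathfrak u/\mathfrak v$.

*Proof.* Put $E=\mathfrak u/\mathfrak v$ and $U=\mathfrak u'/\mathfrak v$. Let $P=U^\perp/(U\cap U^\perp)$, with the opposite form. It has the stated dimension.

Replacing $E$ by $E\oplus P$, without changing $\rho$, tensors the complex with $\mathcal S(P)$. The subspace
$$L=\{(x,\bar x):x\in U^\perp\}\subset E\oplus P$$
is isotropic. It projects injectively to $E$, so $E+L^\perp=E\oplus P$. Moreover $L^\perp\cap E=U$ and $L^\perp=U+L$. Hence $L^\perp/L=U/(U\cap U^\perp)=\mathfrak u'/\mathfrak v'$.

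Lemma 1 applies with the trivial grading on $L^\perp/L$, and gives $D(\mathfrak u')$. ∎

**Independence of the good grading.** Let $h,h'$ be commuting good gradings for $f$, and put $h_t=(1-t)h+th'$. Since $\mathfrak g^f\subset\mathfrak g(h_t\le0)$, the form $\omega$ is nondegenerate on $\mathfrak g(h_t=1)$. It has degree zero for $h'-h$. For $t'\neq t$ near $t$, the image of $\mathfrak g(h_{t'}\ge1)$ in this space is the part where $\pm(h'-h)\ge0$, which is coisotropic. By Lemma 2, the functors for $h$ and $h'$ are multiplicatively isomorphic.

**Lemma 3 (two stages).** Let $C_2$ be a BRST complex functor on an abelian category $\mathcal A$ of modules. Suppose $H_2^i=0$ on $\mathcal A$ for $i\ne0$. For any complex $K$ in $\mathcal A$, the direct-sum total complex satisfies
$$H^n(\operatorname{Tot}C_2(K))\cong H_2(H^nK).$$
In degree zero this respects products and module structures.

*Proof.* The functor $H_2$ is exact. For bounded $K$, the finite filtration by the degree in $K$ gives the isomorphism. A general $K$ is the union of its bounded subcomplexes $K^{-p}\to\dots\to K^{p-1}\to Z^pK$, where $Z^pK$ denotes the cocycles. Both sides commute with this union.

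By naturality, both sides in degree zero are the same quotient of $H_2(Z^0K)$. The two quotient maps respect products and module structures. ∎

Applying Lemma 3 to one simple factor at a time extends (F2) to reductive Lie algebras.

## 4. Proof of Theorem A and Corollary B

Let $\mathfrak g_{i,j}$ be the joint eigenspaces of $(h_1,h_2)$, and put $\mathfrak a_j=\mathfrak a\cap\mathfrak g_{0,j}$. Write $\mathfrak g=\mathfrak a\oplus\mathfrak p$, where $\mathfrak p$ is the sum of the constituents with $r_1>0$. For $0\le t\le1$ put $h_t^*=h_1+th_2$ and
$$\mathfrak u_t=\mathfrak p(h_t^*\ge1)\oplus\mathfrak a_{\ge1},\qquad \mathfrak v_t=\mathfrak p(h_t^*>1)\oplus\mathfrak a_{\ge2}.$$
Write $h=h_1+h_2$. Then $D(\mathfrak u_1)$ defines $C_f$, and its radical is $\mathfrak v_1$. Assume $(*)$ in Steps 1–4.

**Step 1. The radical of $\omega$ on $\mathfrak u_t$ is $\mathfrak v_t$ for $0<t<1$.**

Degrees give $[\mathfrak u_t,\mathfrak u_t]\subset\mathfrak v_t$.

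The form $\omega_1$ kills $\mathfrak a$ and pairs $h_t^*$-degrees with sum $2$. The form $\omega_2$ pairs degrees with sum $2t$. All degrees in $\mathfrak u_t$ are at least $t$, with equality only on $\mathfrak a_1$. Therefore $\omega|_{\mathfrak u_t}$ is pulled back from $\omega_1\oplus\omega_2$ on
$$\mathfrak u_t/\mathfrak v_t=\mathfrak p(h_t^*=1)\oplus\mathfrak a_1.$$

The second summand is nondegenerate. The radical of the first is $\mathfrak p^{f_1}(h_t^*=1)$. In a constituent of $\mathfrak p$, the kernel of $\operatorname{ad}f_1$ has $h_t^*$-degree at most
$$-r_1+tr_2\le-r_1+t(r_1+1)<1.$$
So this radical is zero.

**Step 2. $H^\bullet_{\mathfrak u_t}\cong H^\bullet_f\otimes\mathcal S(P)$ for $0<t<1$.**

Fix $t\in(0,1]$, and let $t'\ne t$ in $(0,1)$ be close to $t$. Then $\mathfrak v_t\subset\mathfrak u_{t'}\subset\mathfrak u_t$. Lemma 2 applies with $s=h_t^*$. The free factor has dimension
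$$\pm\big(\dim\mathfrak p(h_t^*=1,\ h_2>0)-\dim\mathfrak p(h_t^*=1,\ h_2<0)\big),$$
with the plus sign when $t'<t$.

For $t<1$, the form $\omega_1$ pairs these two spaces perfectly, so the difference is zero. Thus the functor is locally constant on $(0,1)$ up to isomorphism, and hence constant.

For $t=1$, only constituents with $r_1+r_2$ odd contribute. They contribute the weights $(1-j,j)$ with $j\equiv r_2\pmod2$, $|j|\le r_2$ and $|1-j|\le r_1$.

- If $r_2\le r_1-1$, these values of $j$ are symmetric about zero, and the contribution is $0$.
- If $r_2=r_1+1$, only $j=-r_2$ is missing, and the contribution is $1$.

This gives the space $P$ of the theorem.

**Step 3. The total complex of the iterated reduction.**

The total differential on $C_{f_2}(C_{f_1}(M))$ is built from the currents $J^x=x+x^{\rm gh}+x^{\rm ne}$, $x\in\mathfrak a_{\ge1}$. The terms $c\,x^{\rm gh}$ are exactly the mixed cubic ghost terms for
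$$\mathfrak u_0=\mathfrak a_{\ge1}\ltimes\mathfrak g(h_1\ge1).$$
So this total complex is $C_{D_0}(M)$, where $D_0=(\mathfrak u_0,E_0,\rho)$ and $E_0=\mathfrak g(h_1=1)\oplus\mathfrak a_1$ carries $\omega_1\oplus\omega_2$. Here $\rho_0=\chi$, the map $\rho_1$ is the projection, and $\rho_2(x)=x^{\rm ne}$ on $\mathfrak a_{\ge1}$, with $\rho_2=0$ on $\mathfrak g(h_1\geq1)$. Take $s=h_\varepsilon^*$ for small $\varepsilon>0$.

Let $m$ be the largest $h_2$-degree in $\mathfrak g(h_1=1)$, and suppose $m>0$. Then $L=\mathfrak g_{1,m}$ is isotropic and is killed by $\mathfrak a_{\ge1}$, so $\rho_2$ takes values in $S^2(L^\perp)$. Give $\mathfrak g_{1,j}$ degree $\varepsilon j$ and $\mathfrak a_1$ degree zero. Both hypotheses of Lemma 1 hold.

The lemma removes $\mathfrak g_{1,-m}$ from the Lie algebra and $\mathfrak g_{1,\pm m}$ from the free fields. Repeat with the largest remaining positive degree. At the end the Lie algebra is $\mathfrak u_\varepsilon$, the free fields are $\mathfrak g_{1,0}\oplus\mathfrak a_1$, and $\rho_2=0$ by degree. This is $D(\mathfrak u_\varepsilon)$.

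With Step 2 we obtain a multiplicative isomorphism
$$H^\bullet\big(\operatorname{Tot}C_{f_2}(C_{f_1}(M))\big)\cong H_f^\bullet(M)\otimes\mathcal S(P).\tag{1}$$
Every subspace used is $h$-stable. So (1) preserves the conformal weights of §2, and $P$ has weight $\frac12$.

**Step 4. Lie algebras.** The complex $C_{f_1}(M)$ is a complex in $\mathrm{KL}(\mathfrak a)$, and $\mathfrak a$ is reductive. By (F2) and Lemma 3, the degree-zero part of the left side of (1) is $H_{f_2}H_{f_1}(M)$. This proves part 2, and part 1 for Lie algebras.

**Step 5. The size of the iterated reduction.** We now drop $(*)$ and allow superalgebras. Put $W_1=W^k(\mathfrak g,f_1)$. We claim that, as graded vector spaces,
$$H_{f_2}(W_1)\cong\operatorname{Sym}\big(\mathbb C[\partial]\otimes(\mathfrak a^{f_2}\oplus\mathfrak p^{f_1})\big),\tag{2}$$
with generators weighted by $1-h/2$.

First let $\mathbb V(U)$ be the Weyl module induced from a finite-dimensional $\mathfrak a$-module $U$. We follow the proof of [KW, Theorem 4.1]. By the PBW theorem,
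$$C_{f_2}(\mathbb V(U))=C^+\otimes C^-(U)$$
as complexes. Here $C^+$ is generated by the $b_u$ and $db_u$, and has cohomology $\mathbb C$. The space $C^-(U)$ is freely generated from $U$ by the creation modes of the $\Phi$'s, the $c$'s and the ghost-corrected currents of $\mathfrak a_{\le0}$. These fields have positive weights, so its weight spaces are finite-dimensional.

Give each mode $X_{(-n-1)}$ of these fields degree $n+\frac12$, and filter decreasingly. Commutators, quadratic terms, derivative terms and the action on $U$ all raise the degree. The leading differential is the Koszul differential of
$$\mathfrak a_{\le1}\to\mathfrak a_{\ge1}^*,\qquad u\mapsto\pm\omega_2(u,\cdot).$$
This map is onto, with kernel $\mathfrak a^{f_2}$. So the cohomology lies in degree zero and has associated graded $U\otimes\operatorname{Sym}(\mathbb C[\partial]\otimes\mathfrak a^{f_2})$.

By (F1), $W_1$ is free over $U(z^{-1}\mathfrak a[z^{-1}])$ on the ordered monomials in the generators from $\mathfrak p^{f_1}$. These generators can be taken $h_2$-homogeneous. The submodules generated by the vectors of weight at most $m$ thus form an exhaustive filtration by Weyl modules. Their tops add up to $\operatorname{Sym}(\mathbb C[\partial]\otimes\mathfrak p^{f_1})$. This proves (2).

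A constituent with $r_1>0$ contributes generators to (2) of weights
$$1+\tfrac{r_1-r_2}2,\ \ 2+\tfrac{r_1-r_2}2,\ \dots,\ 1+\tfrac{r_1+r_2}2.$$
If $r_2\ge r_1+2$, the first weight is $\le0$. This proves part 3.

By the Clebsch–Gordan rule, the same constituent contributes to $W^k(\mathfrak g,f)$ the weights from $1+|r_1-r_2|/2$ to $1+(r_1+r_2)/2$. Constituents with $r_1=0$ contribute equally to both. So under $(*)$ the two sides of part 1 have equal, finite graded dimensions.

**Step 6. Superalgebras.** Assume $(*)$. The inclusion $W_1\subset K=C_{f_1}(V)$ from (F1) gives a graded homomorphism
$$\iota:H_{f_2}(W_1)\to H^0(\operatorname{Tot}C_{f_2}K).$$
Let $\bar K=(K^0/dK^{-1}\to K^1\to\cdots)$. The map $W_1\to\bar K$ is injective, and its cokernel is a union of bounded acyclic complexes. It therefore induces a quasi-isomorphism after applying $\operatorname{Tot}C_{f_2}$.

That map factors through $K$, so $\iota$ is injective. By (1) and Step 5, it is bijective. This proves part 1.

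The last assertion of Theorem A follows because $W^k(\mathfrak g,f)$ has only the vacuum line in weights below $1$. ∎

**Proof of Corollary B.** For disjoint triples, a constituent with $r_1,r_2>0$ has type $(m-1,n-1)$, where $m$ and $n$ are nontrivial block sizes of $f_1$ and $f_2$. This gives the first assertion, and so the isomorphisms in [GJ, Conjecture 4]. The embedding of W-algebras in that conjecture follows by applying the exact functor $H_{f_2}$ to the affine subalgebra of $W_1$.

For a partition $\mu=(\mu_1\ge\mu_2\ge\cdots)$, take $f_1$ of type $(\mu_1,1^p)$ and $f_2\in\mathfrak{sl}_p$ of type $(\mu_2,\mu_3,\dots)$. Then $H_\mu\cong H_{f_2}H_{f_1}$ multiplicatively, and $H_{f_1}$ takes values in $\mathrm{KL}(\mathfrak{sl}_p)$. Induction gives both parts of [CFLN, Conjecture A].

One may instead use an $SL_p$-invariant good grading for the hook. The change of grading in §3 is then equivariant and preserves Dynkin weights. So it matches the $\mathfrak{sl}_p$-currents, which are the only weight-one fields whose zero modes give that action. ∎

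## 5. Proof of Theorem C

Let $\mathbb C^p$ be the space of $\mathfrak s_1$-invariants in $\mathbb C^N$, so that $f_2\in\mathfrak{sl}_p$. Let $\operatorname{pr}:S_{f_1}\to\mathfrak{sl}_p$ be the projection. It is the moment map given by the symbols of the currents $J^x$. Put
$$X=\operatorname{pr}^{-1}(S_{f_2}),\qquad A=H_{f_2}(W_1).$$

The affine space $X$ is the classical Drinfeld–Sokolov reduction of $S_{f_1}$. Passing to $C_2$-algebras in the BRST complex gives a Poisson homomorphism $R_A\to\mathbb C[X]$, where $R_A$ is the $C_2$-algebra of $A$. It is onto, by (F3) for $\mathfrak{sl}_p$ and because $\bar W_1$ surjects onto $\mathbb C[S_{f_1}]$.

Classical Drinfeld–Sokolov reduction is reduction at a character by a free action [GG]. It therefore preserves the codimension of symplectic leaves. So the corank of the Poisson tensor at a point $x$ of $X$, or of $S_f$, is $\dim\mathfrak g^x$. On $S_f$ this is at most $\dim\mathfrak g^f$.

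Suppose $A\otimes\mathcal S(E)\cong W^k(\mathfrak g,f)\otimes\mathcal S(E')$. Take the even parts of the $C_2$-algebras modulo nilpotents. Then $X\times E_{\bar0}$ becomes a smooth closed Poisson subvariety of $S_f\times E'_{\bar0}$. The corank on a Poisson subvariety is at most the ambient corank. Hence
$$\dim\mathfrak g^x\le\dim\mathfrak g^f\quad\text{for all }x\in X.\tag{3}$$

Choose a basis of $\mathbb C^N$ adapted to its irreducible summands. Let $w_1\mapsto\dots\mapsto w_m$ be the given Jordan chain of $f_1$, and $v_1\mapsto\dots\mapsto v_n$ that of $f_2$. Define $y$ by
$$yv_{n-m-1}=w_1,\qquad yw_m=-v_n,$$
and by zero on all other basis vectors. Then $e_1y=ye_1=0$, and $y$ has no $\mathfrak{sl}_p$-component. So $x=f_1+f_2+y$ lies in $X$.

On the span of the two chains, $x$ has the Jordan chains
$$v_1,\dots,v_{n-m-1},\ v_{n-m}+w_1,\dots,v_{n-1}+w_m\qquad\text{and}\qquad v_{n-m},\dots,v_n.$$
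The blocks $(n,m)$ of $f$ have become $(n-1,m+1)$. Since $n\ge m+2$, the orbit of $x$ is strictly smaller than that of $f$. This contradicts (3). ∎

The smallest case is $\mathfrak{sl}_6$ with $m=2$ and $n=4$, where the two coranks are $11$ and $9$.

## 6. Proof of Theorem D

### 6.1 Moving a box

A family of nested integer intervals, or *pyramid*, defines a nilpotent element and an even good grading for it [EK]. By §3 we may use any pyramid for each partition.

Choose intervals $I_r$ with $\mu_r$ elements as follows:

- for $i\le r\le j$, the right endpoint is $0$;
- for $r<i$, the left endpoint is that of $I_i$;
- for $r>j$, the left endpoint is that of $I_j$.

Since $\nu$ is a partition, rows $r<i$ end to the right of $0$ and rows $r>j$ end to the left of $0$.

On the basis $v_{r,m}$, $m\in I_r$, put $f_1v_{r,m}=v_{r,m+1}$ (zero at the end of a row) and $h_1v_{r,m}=-2m\,v_{r,m}$. Let $f_2$ send $v_{i,0}$ to $v_{j,0}$ and kill the other basis vectors. Let $\pi$ be the projection onto the rows $r\ge j$. Put
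$$f=f_1+f_2,\qquad h=h_1-2\pi.$$
We identify diagonal matrices with their traceless parts. In this section $f_1$ and $f_2$ need not commute.

The Jordan chains of $f$ are:

- row $i$, extended by $v_{j,0}$;
- the vectors $v_{j,m}-v_{i,m+1}$ for $m\in I_j\setminus\{0\}$;
- the other rows.

Their positions, measured by $-h/2$, are again nested intervals. So $f$ has type $\nu$ and $h$ is good for it.

Put $s=(h_1+h)/2$ and $\mathfrak u=\mathfrak g(s\ge1)$. In terms of $(h_1,h)$-bidegrees,
$$\mathfrak g(s=1)=\mathfrak g_{[2,0]}\oplus\mathfrak g_{[0,2]},$$
$$\mathfrak g(h_1\ge2)=\mathfrak g_{[2,0]}\oplus\mathfrak g(s\ge2),\qquad \mathfrak g(h\ge2)=\mathfrak g_{[0,2]}\oplus\mathfrak g(s\ge2).$$
The elements $f_1$ and $f_2$ have $s$-degrees $-2$ and $-1$. So $\omega=\omega_1$ on $\mathfrak u$. Since $h_1$ is good for $f_1$, the radical is
$$\mathfrak v=\mathfrak n\oplus\mathfrak g(s\ge2),\qquad \mathfrak n=\mathfrak g^{f_1}\cap\mathfrak g_{[0,2]}.$$

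The spaces $\mathfrak g_{[2,0]}$ and $\mathfrak g_{[0,2]}/\mathfrak n$ are complementary and isotropic in $\mathfrak u/\mathfrak v$, hence Lagrangian. Two applications of Lemma 2 give
$$H^\bullet_{\mathfrak n\ltimes\mathfrak g(h_1\ge2)}\cong H^\bullet_{\mathfrak u}\cong H^\bullet_\nu.\tag{4}$$
As in Step 3, the left side is the cohomology of $\operatorname{Tot}C_{\mathfrak n}(C_{f_1}(M))$, where $C_{\mathfrak n}$ uses the character $\chi_2$.

For $r<r'$, let $\iota_{rr'}$ send $v_{r',m}$ to $v_{r,m}$ and kill the other rows. A nonzero position-preserving map from row $r'$ to row $r$ commutes with $f_1$ exactly when it is a multiple of $\iota_{rr'}$ and the rows have the same right endpoint. So $\mathfrak n$ is abelian, with basis
$$\mathsf e_a=\iota_{i+a-1,\,j}\quad(1\le a\le n),\qquad \chi_2(\mathsf e_a)=\delta_{a1}.$$

Let $-\mathsf x_1$ be the projection onto row $j$, and put $\mathsf x_a=\iota_{i,\,i+a-1}$ for $2\le a\le n$. These commute with each other and lie in $\mathfrak g^{f_1}(h_1=0)$. They satisfy
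$$[\mathsf x_1,\mathsf e_b]=\mathsf e_b,\qquad[\mathsf x_a,\mathsf e_b]=\delta_{ab}\mathsf e_1\quad(a\ge2).$$
Let $\mathfrak b$ be the span of the $\mathsf x_a$ and $\mathsf e_a$. We use the same letters for their currents from (F1). Invariance under the row projections shows that the level vanishes on all pairs of these except possibly $(\mathsf x_1,\mathsf x_1)$.

### 6.2 Localization

Call a smooth $\hat{\mathfrak b}$-module *integrable* if $\mathfrak b[z]$ acts locally finitely, $\mathsf x_{1(0)}$ acts semisimply, and all other nonnegative modes of the $\mathsf x_a,\mathsf e_a$ act locally nilpotently. These modules form an abelian category containing the terms of $C_{f_1}(M)$.

**Lemma 4.** For integrable $N$, we have $H^i_{\mathfrak n}(N)=0$ for $i\ne0$. If $\mathsf x_{1(0)}$ has integer eigenvalues, then
$$N[\mathsf e_{1(-1)}^{-1}]\cong H_{\mathfrak n}(N)\otimes\Pi\otimes\beta\gamma^{\otimes(n-1)}.$$
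If $N$ is also a vertex algebra containing the currents, the map from $N$ to the right side is a vertex algebra homomorphism.

*Proof.* Split $N$ by the eigenvalues of $\mathsf x_{1(0)}$ modulo $\mathbb Z$, and shift this mode by a scalar on each summand. This preserves the relations of $\hat{\mathfrak b}$ and does not change $C_{\mathfrak n}(N)$. So we may assume the eigenvalues are integers.

Let $\mathcal D$ be the $\beta\gamma$-system with $[\beta_{a\,\lambda}\gamma_b]=\delta_{ab}$, $1\le a,b\le n$. Its localization $\mathcal D^\circ$ at $\gamma_{1(-1)}$ is a vertex algebra [MSV]. Put $A=N\otimes\mathcal F(\mathfrak n)$, and consider
$$B=A\otimes\mathcal D\ \subset\ B^\circ=A\otimes\mathcal D^\circ,\qquad Q=\sum c^a(\mathsf e_a+\gamma_a).$$
We compute $H^\bullet(B^\circ)$ in two ways.

*First computation.* The operator $T=(\sum\beta_a\mathsf e_a)_{(0)}$ is a sum of commuting terms, only finitely many of which are nonzero on a given vector. Each term contains an annihilation mode of some $\beta_a$ or a nonnegative mode of some $\mathsf e_a$. So $T$ is locally nilpotent.

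Conjugation by $e^T$ takes $\sum c^a\gamma_a$ to $Q$. The former defines a Koszul differential on $\mathcal D\otimes\mathcal F(\mathfrak n)$ with cohomology $\mathbb C$. Hence $v\mapsto[e^Tv]$ is a multiplicative isomorphism $N\cong H^\bullet(B)$, in degree zero.

The mode $(\mathsf e_1+\gamma_1)_{(-1)}$ is null-homotopic, and $\mathsf e_{1(-1)}$ commutes with $T$. So $\gamma_{1(-1)}$ acts on the cohomology as $-\mathsf e_{1(-1)}$. Localization is exact, and therefore
$$H^\bullet(B^\circ)=N[\mathsf e_{1(-1)}^{-1}],\quad\text{in degree zero}.\tag{5}$$

*Second computation.* Put $y_1=\gamma_1$ and $p_1=\sum_b\gamma_b\beta_b$. For $a\ge2$ put $y_a=\gamma_a/\gamma_1$ and $p_a=\gamma_1\beta_a$. These fields and $y_1^{-1}$ generate $\mathcal D^\circ$.

The $y_a$ are coordinates on the group $S=\mathbb G_m\times\mathbb G_a^{n-1}$. With $y_1^{-1}$, they generate the algebra $\mathcal O$ of functions on its arc group $JS$. The nonnegative modes of the $p_a$ act on $\mathcal O$ by infinitesimal translations.

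The $p_a$ act on the $\gamma_b$ as the $\mathsf x_a$ act on the $\mathsf e_b$. So the currents
$$P_a=\mathsf x_a+\mathsf x_a^{\rm gh}+p_a$$
are closed, where $\mathsf x_a^{\rm gh}$ is the action on $\mathcal F(\mathfrak n)$. Their brackets are $[P_{a\,\lambda}P_b]=\kappa\lambda\,\delta_{a1}\delta_{b1}$ for a constant $\kappa$. Replacing $P_1$ by $P_1-\frac\kappa2y_1^{-1}\partial y_1$ makes them commute.

The $P_a$ and $\mathcal O$ now satisfy the defining relations of the simple vertex algebra $\Pi\otimes\beta\gamma^{\otimes(n-1)}$. They generate a copy $\mathcal D'$ of it, consisting of closed fields.

By integrability, $A$ is a rational $JS$-module. Let $\Omega=(A\otimes\mathcal O)^{JS}$. It is a subcomplex, killed by all nonnegative modes of $\mathcal D'$. As for any rational representation of an affine group scheme, evaluation at the identity gives $\Omega\cong A$, and multiplication gives $\Omega\otimes\mathcal O\cong A\otimes\mathcal O$.

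Evaluation sets $\gamma_a=\delta_{a1}$. So it identifies $\Omega$ with the complex $C_{\mathfrak n}(N)$, multiplicatively.

Consider the action map $\Omega\otimes\mathcal D'\to B^\circ$. It is injective because $\mathcal D'$ is simple. Its image contains $A\otimes\mathcal O$. If the image contains $A\otimes v$, it also contains $A\otimes p_{a(m)}v$, since $P_a-p_a$ involves only fields on $A$ and fields of $\mathcal O$. As the $p_a$ and $\mathcal O$ generate $\mathcal D^\circ$, the map is onto. Thus
$$H^\bullet(B^\circ)\cong H^\bullet_{\mathfrak n}(N)\otimes\mathcal D'.$$
Comparison with (5) proves the lemma. ∎

### 6.3 Conclusion

By Lemma 4, we may apply Lemma 3 to the left side of (4). This gives $H_{\mathfrak n}H_\mu\cong H_\nu$, which is part 1.

For a quotient $M$ of $V$, the mode $\mathsf x_{1(0)}$ has integer eigenvalues on $N=H_\mu(M)$. Lemma 4 then gives the homomorphism in part 2. For $M=V$, the field $\mathsf e_1$ is one of the free generators in (F1). So $\mathsf e_{1(-1)}$ is injective, and hence so is the localization map. ∎
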